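\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[english]{babel}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\re{\mathbb R}
\newcommand\n{\mathbb N}
\newcommand\ph{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\loc{\mathrm{loc}}
\newcommand\dxt{\,dx\,dt}
\newcommand\LH{L^2_\loc(0,T;H^1_\loc(\Omega))}
\newcommand\D{\mathcal D}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}

\title[Very weak solutions and supersolutions]{Sharp regularity of very weak solutions and supersolutions to the porous medium equation}
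\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the integrability under which the various notions of solution to the slow diffusion porous medium equation agree. Every non-negative distributional supersolution in $L^m_\loc$ has an $m$-supercaloric representative, and its powers have square integrable gradients in the optimal range of exponents. For solutions of variable sign, we find an explicit threshold $p_m\in(m,m+1)$. Distributional solutions in $L^{p_m}_\loc$ are H\"older continuous weak solutions, whereas there are compactly supported, unbounded ones which belong to $L^q$ for every $q<p_m$. The proofs rest on discrete obstacle problems and on convex integration.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the regularity that has to be assumed in the definition of solutions and supersolutions to the porous medium equation
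\begin{equation}\label{eq:PME}
\partial_t u-\Delta\phi(u)=0\quad\text{in }\Omega_T,\qquad \phi(u):=|u|^{m-1}u.
\end{equation}
Here, $m>1$, $\Omega\subset\re^n$ is a bounded domain, $n\ge1$, and $\Omega_T=\Omega\times(0,T)$. The two customary definitions require, respectively,
\begin{equation}\label{eq:two}
|u|^{m-1}u\in\LH\quad\text{or}\quad |u|^{\frac{m-1}2}u\in\LH .
\end{equation}
B\"ogelein, Lehtel\"a and Sturm \cite{BLS} proved that they lead to the same non-negative solutions. They deduced this from their main theorem, which states that locally bounded $m$-supercaloric functions (see Def.~\ref{def:supercaloric}) satisfy the second condition in \eqref{eq:two}. The first one had been established for these functions by Kinnunen and Lindqvist \cite{KL}.

However, \eqref{eq:PME} makes sense in distributions as soon as $u\in L^m_\loc(\Omega_T)$. The resulting objects are called \emph{very weak} solutions and supersolutions, and one may ask whether any further assumption is needed at all. For non-negative solutions, none is needed, by a theorem of Dahlberg and Kenig \cite{DK}. For non-negative supersolutions, the best result known to us is due to Lehtel\"a and Lukkari \cite{LL}, who showed that \emph{continuous} very weak supersolutions are weak supersolutions and $m$-supercaloric. They left open whether continuity can be relaxed to lower semicontinuity and local boundedness. Our first theorem dispenses with all of these assumptions.

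\begin{theorem}\label{thm:super}
For a non-negative function $u\in L^m_\loc(\Omega_T)$, the following properties are equivalent:
\begin{enumerate}
\item[(i)] $u$ is a very weak supersolution to \eqref{eq:PME};
\item[(ii)] $\min\{u,k\}$ is a weak supersolution to \eqref{eq:PME} for every $k>0$;
\item[(iii)] $u$ coincides a.\,e.\ with an $m$-supercaloric function.
\end{enumerate}
If they hold, then
\begin{align}
\min\{u,k\}^\alpha&\in\LH&&\text{for all $k>0$ and }\alpha>\tfrac{m-1}2,\label{eq:range1}\\
u^\alpha&\in\LH&&\text{for }\tfrac{m-1}2<\alpha<\tfrac m2.\label{eq:range2}
\end{align}
Neither assertion extends to any other exponent $\alpha>0$.
\end{theorem}

The gradient regularity in \cite[Thm.~1.1]{BLS} is the case of locally bounded $u$ and $\alpha=\frac{m+1}2$. The exponents in \eqref{eq:range1} and \eqref{eq:range2} are those that appear in the Caccioppoli estimates for positive weak supersolutions in \cite[Lemma~2.4]{Le} and \cite{KLLP}, and the equivalence of (ii) and (iii) goes back to \cite{AL,KL}. The new point is that everything follows from (i).

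We next allow solutions to change their sign. In this case, the theorem of Dahlberg and Kenig turns out to be false, and the exponent $m$ has to be replaced by
\begin{equation}\label{eq:pm}
p_m:=\max_{s>0}P(s),\qquad P(s):=\frac{ms^m}{1+s^m}+\frac1{1+s}.
\end{equation}
This number is independent of the dimension and satisfies $m<p_m<m+1$. For instance, $p_2\approx2.09$.

\begin{theorem}\label{thm:signed}
For a very weak solution $u\colon\Omega_T\to\re$ to \eqref{eq:PME}, the following properties are equivalent:
\begin{enumerate}
\item[(i)] $u\in L^{p_m}_\loc(\Omega_T)$;
\item[(ii)] $u$ is locally essentially bounded from below;
\item[(iii)] $u$ satisfies one of the two conditions in \eqref{eq:two};
\item[(iv)] $u$ has a locally H\"older continuous representative, and
\[
|u|^{\alpha-1}u\in\LH\quad\text{for every }\alpha>\tfrac m2.
\]
\end{enumerate}
\end{theorem}

The exponent in (i) cannot be lowered, for any $m>1$ and in any dimension.

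\begin{theorem}\label{thm:counter}
Let $Q=(0,1)^{n+1}$. There exists a very weak solution $u$ to the porous medium equation in $\re^{n+1}$ which vanishes outside $Q$ and belongs to $L^q(Q)$ for every $q<p_m$, but does not belong to $L^{p_m}(O)$ for any non-empty open set $O\subset Q$.
\end{theorem}

\begin{remark}
Since (iv) contains both conditions in \eqref{eq:two}, Theorem~\ref{thm:signed} extends \cite[Thm.~1.2]{BLS} to signed solutions. It also contains the result of \cite{DK}. The bound $\alpha>\frac m2$ is optimal, as the stationary solution $|x_1|^{1/m}\sign x_1$ shows. By Theorem~\ref{thm:counter}, the Cauchy problem with zero initial datum has non-trivial solutions in $L^q$ for $m\le q<p_m$.
\end{remark}

Theorem~\ref{thm:counter} is a parabolic counterpart of the irregular solutions to the $p$-Laplace equation found by Colombo and Tione \cite{CT}. We use their staircase construction, which builds on the staircase laminates of Faraco \cite{Fa}. The function $P$ already occurs in \cite{CT}, where it is denoted by $G_p(1/s)$ with $p=m+1$, and so does the observation that one-sided bounds exclude such examples. For linear elliptic equations in the plane, staircase laminates are known to yield the exact threshold; see \cite{AFS}. The main content of Theorem~\ref{thm:signed} is that they also do so for \eqref{eq:PME}, and that regularity holds at the threshold itself.

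Let us finally describe the ideas of the proofs. Since mollification does not commute with $\phi$, we need inequalities which are valid for arbitrary smooth functions and whose growth is so mild that they survive the passage to the limit. We obtain them from obstacle problems on a finite grid, for which no regularity theory is required. In Section~\ref{sec:grad}, a double obstacle problem for the backward heat equation provides a test function that yields a Kato inequality. Hence, very weak supersolutions can be truncated, and we then estimate the gradients of the truncations. In Section~\ref{sec:int}, two successive obstacle problems give a quasiconvexity inequality for an integrand of growth $p_m$, by which we raise the integrability of signed solutions from $p_m$ to $m+1$. Section~\ref{sec:irr} prepares the counterexample, and the theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

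We write $z=(x,t)$ for points in $\re^{n+1}$, $u_\pm=\max\{\pm u,0\}$, and $U_{t_1,t_2}=U\times(t_1,t_2)$. The parabolic boundary of this cylinder is $\partial_pU_{t_1,t_2}=(\overline U\times\{t_1\})\cup(\partial U\times(t_1,t_2))$. For $0<r\le1$ and a center $z_0=(x_0,t_0)$, which is usually suppressed, we put
\[
K_r=x_0+(-r,r)^n,\qquad Q_r=Q_r(z_0)=K_r\times(t_0-r,t_0+r).
\]
Differential inequalities are understood in the sense of distributions, and the value of the constant $C$ may change at each occurrence.

\begin{definition}\label{def:weak}
A function $u\in L^m_\loc(\Omega_T)$ is a \emph{very weak supersolution} to \eqref{eq:PME} if
\[
\iint_{\Omega_T}\big(u\,\partial_t\ph+\phi(u)\Delta\ph\big)\dxt\le0
\]
for all non-negative $\ph\in C_0^\infty(\Omega_T)$, and a \emph{very weak solution} if equality always holds. If, in addition, $\phi(u)\in\LH$, we speak of a \emph{weak supersolution} and a \emph{weak solution}, respectively.
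\end{definition}

\begin{definition}\label{def:supercaloric}
A lower semicontinuous function $u\colon\Omega_T\to[0,\infty]$ which is finite on a dense set is \emph{$m$-supercaloric} if, for every $U_{t_1,t_2}\Subset\Omega_T$ and every weak solution $w\in C^0(\overline{U_{t_1,t_2}})$ with $w\le u$ on $\partial_pU_{t_1,t_2}$, we have $w\le u$ in $U_{t_1,t_2}$.
\end{definition}

As in \cite{KLLP}, and in contrast to \cite{BLS}, we do not require weak supersolutions to be continuous in time. This cannot be expected, since the characteristic function of $\{t>t_0\}$ is $m$-supercaloric. We will use the following known results.

\begin{lemma}\label{lem:known}
\begin{enumerate}
\item[(a)] If $u$ is $m$-supercaloric, then $\min\{u,k\}$ is a weak supersolution for every $k>0$ \textup{(\cite[Thm.~3.2]{KL})}.
\item[(b)] Every non-negative weak supersolution has a lower semicontinuous representative \textup{(\cite[Thm.~1.1]{AL})}.
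\item[(c)] Every locally bounded weak solution $u\in C^0((0,T);L^{m+1}_\loc(\Omega))$, of arbitrary sign, has a locally H\"older continuous representative \textup{(\cite[Thm.~1.1]{Liao})}.
\end{enumerate}
\end{lemma}

Next, we introduce the discrete setting. Given $\ell>0$ and $h>0$ such that $\ell/h\ge3$ is an integer, let $X_h=(h\mathbb Z/\ell\mathbb Z)^{n+1}$. For $f\colon X_h\to\re$, we define
\begin{gather*}
\Delta_hf(x,t)=\frac1{h^2}\sum_{i=1}^n\big(f(x+he_i,t)+f(x-he_i,t)-2f(x,t)\big),\\
D^\pm f(x,t)=\pm\frac{f(x,t\pm h)-f(x,t)}h .
\end{gather*}
Sums without an index are taken over $X_h$. Summation by parts gives
\begin{equation}\label{eq:parts}
\sum g\,\Delta_hf=\sum f\,\Delta_hg,\qquad\sum g\,D^+f=-\sum f\,D^-g .
\end{equation}
In particular, $\Delta_hf$ and $D^\pm f$ have sum zero. With the spatial forward difference gradient $\nabla_h$, we also obtain
\begin{equation}\label{eq:null}
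\pm\sum\Delta_hf\,D^\pm f=\frac h2\sum|\nabla_hD^\pm f|^2\ge0 .
\end{equation}
Moreover, if $f\le g$ on $X_h$, then, at every point where $f=g$,
\begin{equation}\label{eq:touch}
\Delta_hf\le\Delta_hg,\qquad D^+f\le D^+g,\qquad D^-f\ge D^-g .
\end{equation}
Functions in $C_0^\infty(\re^{n+1})$ are regarded as functions on $X_h$ by fixing $\ell$ so large that their supports lie in $(-\frac\ell2,\frac\ell2)^{n+1}$. Their difference quotients converge uniformly to the corresponding derivatives as $h\to0$.

Finally, we recall three standard tools. They can be found in \cite[Prop.~I.3.1]{DiB}, \cite[Lemma~I.4.1]{DiB} and \cite[Lemma~6.1]{Giusti}.

\begin{lemma}\label{lem:tools}
\begin{enumerate}
\item[(a)] If $g\in L^2(t_1,t_2;H^1_0(U))\cap L^\infty(t_1,t_2;L^1(U))$, then
\[
\iint_{U_{t_1,t_2}}|g|^{2+\frac2n}\dxt\le C(n)\iint_{U_{t_1,t_2}}|\nabla g|^2\dxt\,\Big(\esssup_{t_1<t<t_2}\int_U|g|\,dx\Big)^{\frac2n}.
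\]
\item[(b)] Let $y_j\ge0$ satisfy $y_{j+1}\le Cb^jy_j^{1+\sigma}$ with $C,b>1$ and $\sigma>0$. If $y_0$ is sufficiently small in terms of $C,b,\sigma$, then $y_j\to0$.
\item[(c)] Let $I\colon[r_0,R_0]\to[0,\infty)$ be bounded, $0\le\theta<1$ and $A,\sigma>0$. If $I(r)\le\theta I(R)+A(R-r)^{-\sigma}$ whenever $r_0\le r<R\le R_0$, then $I(r_0)\le C(\theta,\sigma)A(R_0-r_0)^{-\sigma}$.
\end{enumerate}
\end{lemma}

\section{Gradient estimates for truncations}\label{sec:grad}

We begin with a Kato inequality which assumes no differentiability. As in the uniqueness proof of Brezis and Crandall \cite{BC}, the test function comes from an auxiliary problem with constant coefficients. Here, two obstacles keep it non-negative and compactly supported.

\begin{lemma}\label{lem:kato}
Let $O\subset\re^{n+1}$ be open, and let $f,g\in L^1_\loc(O)$ satisfy $\sign f=\sign g$ a.\,e.\ and $\partial_tf\le\Delta g$ in $O$. Assume one of the following conditions:
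\begin{enumerate}
\item[(a)] $f_+,g_+\in L^\infty_\loc(O)$;
\item[(b)] $f_-,g_-\in L^\infty_\loc(O)$;
\item[(c)] $f\in L^{m+1}_\loc(O)$ and $g\in L^{(m+1)/m}_\loc(O)$.
\end{enumerate}
Then, $\partial_tf_+\le\Delta g_+$ in $O$.
\end{lemma}

\begin{proof}
Fix $0\le\ph\in C_0^\infty(O)$ and $\delta\in(0,1)$. For functions $F,G$, we set
\[
I_\delta(F,G)=\tfrac1\delta\big[(F+\delta\Delta\ph)_+(G+\delta\partial_t\ph)_+-F_+G_+\big].
\]
This expression vanishes outside $\supp\ph$, and
\begin{equation}\label{eq:Igrowth}
|I_\delta(F,G)|\le C(\ph)(1+|F|+|G|).
\end{equation}
We claim that
\begin{equation}\label{eq:katosmooth}
\iint I_\delta(F,G)\dxt\ge-\frac1\delta\iint(FG)_-\dxt
\end{equation}
for all $F,G\in C_0^\infty(\re^{n+1})$ with $\partial_tF\le\Delta G$ on $\supp\ph$.

For $\psi\colon X_h\to\re$, we abbreviate $A=F+\delta\Delta_h\psi$ and $B=G+\delta D^+\psi$. We call $\psi$ admissible if $0\le\psi\le\ph$, and $A+B\ge0$ wherever $\psi>0$. The admissible functions form a compact set which contains $0$, and we choose one for which $\sum\psi$ is maximal. Then, $\psi=\ph$ wherever $A+B>0$. Otherwise, we could slightly increase $\psi$ at such a point, since by \eqref{eq:touch} this does not decrease $A+B$ at any other point.

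At a point where $A,B>0$, we thus have $\psi=\ph$, and \eqref{eq:touch} gives $A\le F+\delta\Delta_h\ph$ and $B\le G+\delta D^+\ph$. At a point where $A,B<0$, we have $\psi=0$, and \eqref{eq:touch} gives $F\le A$ and $G\le B$. At all other points, $AB\le0$. Therefore,
\[
AB\le(F+\delta\Delta_h\ph)_+(G+\delta D^+\ph)_++F_-G_-\quad\text{on }X_h .
\]
Using $FG=F_+G_++F_-G_--(FG)_-$, and then \eqref{eq:parts} and \eqref{eq:null}, we find
\begin{align*}
&\sum\big[(F+\delta\Delta_h\ph)_+(G+\delta D^+\ph)_+-F_+G_++(FG)_-\big]\ge\sum(AB-FG)\\
&\qquad=-\delta\sum\psi\,(D^-F-\Delta_hG)+\delta^2\sum\Delta_h\psi\,D^+\psi
\ge-\delta\sum\ph\,(D^-F-\Delta_hG)_+ .
\end{align*}
Multiplying by $h^{n+1}/\delta$ and letting $h\to0$ proves \eqref{eq:katosmooth}.

Now, let $f_\eps,g_\eps$ be standard mollifications in space and time, and let $\zeta\in C_0^\infty(O)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ near $\supp\ph$. For small $\eps$, we may apply \eqref{eq:katosmooth} to $F=\zeta f_\eps$ and $G=\zeta g_\eps$. In the cases (a) and (b), we have
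\[
(f_\eps g_\eps)_-=(f_\eps)_+(g_\eps)_-+(f_\eps)_-(g_\eps)_+\le C(|f_\eps|+|g_\eps|)\quad\text{on }\supp\zeta .
\]
Since $fg\ge0$, Vitali's theorem shows that $(f_\eps g_\eps)_-\to0$ in $L^1(\supp\zeta)$. The same holds in the case (c), because then $f_\eps g_\eps\to fg$ in $L^1_\loc(O)$. In view of \eqref{eq:Igrowth}, we obtain $\iint I_\delta(f,g)\dxt\ge0$ in the limit $\eps\to0$. Finally, $\sign f=\sign g$ implies that $I_\delta(f,g)\to f_+\partial_t\ph+g_+\Delta\ph$ a.\,e.\ as $\delta\to0$, and dominated convergence completes the proof.
\end{proof}

The next lemma produces a gradient for bounded very weak solutions with measure data. Its proof uses a time-integrated test function of Ole\u{\i}nik type; cf.\ \cite[Thm.~5.3]{Vaz}.

\begin{lemma}\label{lem:energy}
Let $\beta\colon[0,b]\to[0,M]$ be non-decreasing and Lipschitz continuous with constant $L$, and let $\beta(0)=0$. Let $f\colon Q_R\to[0,b]$ be measurable, put $g=\beta(f)$, and assume that $\nu=\partial_tf-\Delta g$ is a finite signed measure in $Q_R$. Then, for $0<r<R$, we have $\nabla g\in L^2(Q_r,\re^n)$ and
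\[
\iint_{Q_r}|\nabla g|^2\dxt\le\frac{C(n)MS}{(R-r)^2},\qquad S:=|\nu|(Q_R)+(1+L)\iint_{Q_R}f\dxt .
\]
\end{lemma}

\begin{proof}
Let $d=R-r$. We choose $\zeta_1,\zeta_2,\zeta_3\in C_0^\infty(Q_R)$ with values in $[0,1]$ such that $\zeta_1=1$ on $Q_r$, $\zeta_{i+1}=1$ near $\supp\zeta_i$, and $|\nabla\zeta_i|^2+|\partial_t\zeta_i|+|\Delta\zeta_i|\le Cd^{-2}$. In what follows, $\tau>0$ is sufficiently small, and in particular $\tau\le d^2/(1+L)$. We write
\[
\delta_\tau f(x,t)=f(x,t+\tau)-f(x,t),\qquad Z(x,t)=\int_0^\tau g(x,t+s)\,ds .
\]
Near $\supp\zeta_3$, we have $0\le Z\le\tau M$, $\partial_tZ=\delta_\tau g$, and
\begin{equation}\label{eq:Z}
\Delta Z=\delta_\tau f-\nu_\tau
\end{equation}
with a measure $\nu_\tau$ of total variation at most $\tau S$. Moreover, the integral of $Z^2$ over this region is at most $\tau^2MS$. We mollify \eqref{eq:Z}, multiply by $\zeta_i^2$ times the mollification of $Z$, and integrate by parts. In the limit, we see that $\nabla Z$ exists and that
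\begin{equation}\label{eq:Z1}
\iint\zeta_i^2|\nabla Z|^2\dxt\le-\iint\zeta_i^2Z\,\delta_\tau f\dxt+Cd^{-2}\tau^2MS .
\end{equation}
For $i=3$, this implies
\begin{equation}\label{eq:Z2}
(1+L)\iint\zeta_3^2|\nabla Z|^2\dxt\le C\tau MS .
\end{equation}
In the same way, we test \eqref{eq:Z} with $\zeta_2^2\partial_tZ$. Since $|\partial_tZ|\le M$, we get
\[
\iint\zeta_2^2\,\delta_\tau f\,\delta_\tau g\dxt\le\tau MS+\iint\big(\zeta_2\partial_t\zeta_2|\nabla Z|^2-2\zeta_2\,\delta_\tau g\,\nabla\zeta_2\cdot\nabla Z\big)\dxt .
\]
By $|\delta_\tau g|^2\le L\,\delta_\tau f\,\delta_\tau g$, Young's inequality and \eqref{eq:Z2}, it follows that
\begin{equation}\label{eq:Z3}
\iint\zeta_2^2\,\delta_\tau f\,\delta_\tau g\dxt\le Cd^{-2}\tau MS\quad\text{for all small }\tau .
\end{equation}
The primitive $\Psi(y)=\int_0^y\beta$ is convex. Hence, for $y_0,y_1,y_2\in[0,b]$,
\begin{align*}
\Psi(y_2)-\Psi(y_0)&\le\beta(y_2)(y_2-y_1)+\beta(y_1)(y_1-y_0)\\
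&=\beta(y_1)(y_2-y_0)+\big(\beta(y_2)-\beta(y_1)\big)(y_2-y_1).
\end{align*}
We insert the values of $f$ at the times $t$, $t+s$, $t+\tau$ and integrate over $s\in(0,\tau)$ to obtain
\[
-Z\,\delta_\tau f\le-\tau\,\delta_\tau\Psi(f)+\int_0^\tau(\delta_{\tau-s}f\,\delta_{\tau-s}g)(x,t+s)\,ds .
\]
We multiply by $\zeta_1^2$ and integrate. In the first term on the right, we move the difference onto $\zeta_1^2$ and use $0\le\Psi(f)\le Mf$. To the second one, we apply \eqref{eq:Z3}. Both are bounded by $Cd^{-2}\tau^2MS$, so that \eqref{eq:Z1} yields
\[
\iint_{Q_r}|\nabla(Z/\tau)|^2\dxt\le Cd^{-2}MS .
\]
Since $Z/\tau\to g$ in $L^2(Q_r)$ as $\tau\to0$, the lemma follows.
\end{proof}

We will apply this estimate between two levels $0<k<l\le2k$ of a function $u$. We set
\[
f_{k,l}=\min\{u_+,l\}-\min\{u_+,k\},\qquad g_{k,l}=\min\{u_+,l\}^m-\min\{u_+,k\}^m,
\]
and $\nu_{k,l}=\partial_tf_{k,l}-\Delta g_{k,l}$. If $\nu_{k,l}$ is a finite measure in $Q_R$, then Lemma~\ref{lem:energy} with $\beta(y)=(k+y)^m-k^m$ gives
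\begin{equation}\label{eq:slice}
\iint_{Q_r}|\nabla g_{k,l}|^2\dxt\le\frac{Ck^m}{(R-r)^2}\Big(|\nu_{k,l}|(Q_R)+(k+k^m)\,|Q_R\cap\{u>k\}|\Big)
\end{equation}
with $C=C(n,m)$. In that case, for $\alpha>0$, the function
\[
v_k:=\min\{u_+,2k\}^\alpha-\min\{u_+,k\}^\alpha=(k^m+g_{k,2k})^{\alpha/m}-k^\alpha
\]
satisfies
\begin{equation}\label{eq:vk}
|\nabla v_k|\le C(m,\alpha)\,k^{\alpha-m}|\nabla g_{k,2k}| .
\end{equation}

\begin{lemma}\label{lem:super}
Let $u$ be a non-negative very weak supersolution. Then, \eqref{eq:range1} and \eqref{eq:range2} hold, and $u_k=\min\{u,k\}$ is a weak supersolution for every $k>0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:kato}\,(a), applied to $f=k-u$ and $g=k^m-u^m$, shows that $\mu_k=\partial_tu_k-\Delta u_k^m$ is a non-negative Radon measure. Let $Q_r\Subset Q_R\Subset Q_{R'}\Subset\Omega_T$. Testing with a cut-off function, we find
\[
\mu_k(Q_R)+(k+k^m)|Q_R\cap\{u>k\}|\le C\iint_{Q_{R'}}(u_k+u_k^m)\dxt\le C\min\{k,1\},
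\]
where $C$ depends on $u$ and the cubes, but not on $k$. As $\nu_{k,2k}=\mu_{2k}-\mu_k$, we infer from \eqref{eq:slice} and \eqref{eq:vk} that
\[
\iint_{Q_r}|\nabla v_k|^2\dxt\le Ck^{2\alpha-m}\min\{k,1\}.
\]
If $2\alpha>m-1$, the series $u_k^\alpha=\sum_{j\ge1}v_{2^{-j}k}$ therefore converges in $L^2(Q_r)$ together with its gradient. If also $2\alpha<m$, the same is true for $u^\alpha=\sum_{j\in\mathbb Z}v_{2^j}$. This proves \eqref{eq:range1} and \eqref{eq:range2}. The last assertion follows from $\mu_k\ge0$ and \eqref{eq:range1} with $\alpha=m$.
\end{proof}

For solutions, the same estimates also give local boundedness.

\begin{lemma}\label{lem:bounded}
Let $u$ be a very weak solution which belongs to $L^{m+1}_\loc(\Omega_T)$ or is locally bounded from below. Then, $u$ is locally bounded, $u\in C^0((0,T);L^{m+1}_\loc(\Omega))$, and $|u|^{\alpha-1}u\in\LH$ for every $\alpha>\frac m2$.
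\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kato},
\[
\sigma_k:=\Delta(\phi(u)-k^m)_+-\partial_t(u-k)_+\ge0\quad\text{for every }k>0,
\]
and the same holds with $-u$ in place of $u$. We estimate $u_+$ using only this property, so that the conclusions also apply to $u_-$. For $Q_R\Subset\Omega_T$, let
\[
Y(k,R)=\iint_{Q_R\cap\{u>k\}}(u+u^m)\dxt .
\]
Testing $\sigma_k$ with cut-off functions, we get, for all $r<R$,
\begin{equation}\label{eq:mass}
\sigma_k(Q_r)+\esssup_{|t-t_0|<r}\int_{K_r}(u-k)_+\,dx\le\frac{C\,Y(k,R)}{(R-r)^2}.
\end{equation}
Since $\nu_{k,l}=\sigma_l-\sigma_k$, we may combine \eqref{eq:mass} and \eqref{eq:slice} via an intermediate radius to find
\begin{equation}\label{eq:slice2}
\iint_{Q_r}|\nabla g_{k,l}|^2\dxt\le\frac{Ck^m\,Y(k,R)}{(R-r)^4}\quad\text{for }0<k<l\le2k .
\end{equation}
We apply Lemma~\ref{lem:tools}\,(a) to $\zeta g_{k,l}$, where $\zeta\in C_0^\infty(K_{(r+R)/2})$ is a cut-off function equal to $1$ on $K_r$. Note that $g_{k,l}\le Ck^{m-1}\min\{k,(u-k)_+\}$, and that $g_{k,l}\ge k^{m-1}(l-k)$ on $\{u>l\}$. Thus, \eqref{eq:mass} and \eqref{eq:slice2} lead to
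\begin{equation}\label{eq:level}
|Q_r\cap\{u>l\}|\le\frac C{(R-r)^8}\Big(\frac k{l-k}\Big)^4k^{-m-\frac2n}\,Y(k,R)^{1+\frac2n}.
\end{equation}

If $u_+\in L^q_\loc(\Omega_T)$ for some $q\ge m$, then $Y(k,R)\le Ck^{m-q}$ for $k\ge1$. Hence, \eqref{eq:level} gives $|Q_r\cap\{u>2k\}|\le Ck^{-q-2/n}$, and so $u_+\in L^{q+1/n}_\loc(\Omega_T)$. Starting from $q=m$, we see that $u_+$ is locally integrable to every power. Now, let $k\ge1$ and
\[
k_j=k(2-2^{-j}),\qquad r_j=\tfrac R2(1+2^{-j}),\qquad y_j=|Q_{r_j}\cap\{u>k_j\}| .
\]
H\"older's inequality gives $Y(k_j,r_j)\le Cy_j^{(n+1)/(n+2)}$, and \eqref{eq:level} becomes $y_{j+1}\le C2^{12j}y_j^{1+1/n}$ with $C$ independent of $j$ and $k$. For large $k$, Lemma~\ref{lem:tools}\,(b) shows that $u\le2k$ a.\,e.\ in $Q_{R/2}$. Consequently, $u$ is locally bounded.

By \eqref{eq:slice2} and \eqref{eq:vk}, we have $\iint_{Q_r}|\nabla v_k|^2\dxt\le Ck^{2\alpha-m}$ for all $k>0$. Summing over dyadic levels as in Lemma~\ref{lem:super}, we obtain $u_\pm^\alpha\in\LH$ for $\alpha>\frac m2$.

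Finally, Lemma~\ref{lem:kato} applied to $\pm(\delta_\tau u,\delta_\tau\phi(u))$ yields $\partial_t|\delta_\tau u|\le\Delta|\delta_\tau\phi(u)|$. As in \eqref{eq:mass}, it follows that
\[
\esssup_{|t-t_0|<r}\int_{K_r}|\delta_\tau u|\,dx\le C\iint_{Q_R}\big(|\delta_\tau u|+|\delta_\tau\phi(u)|\big)\dxt\to0\quad\text{as }\tau\to0 .
\]
Thus, the Steklov averages of $u$ converge in $L^\infty(t_0-r,t_0+r;L^1(K_r))$, and $u$ is continuous in time with values in $L^1_\loc(\Omega)$. By local boundedness, we may replace $L^1_\loc$ by $L^{m+1}_\loc$.
\end{proof}

\section{Integrability estimates for signed solutions}\label{sec:int}

From now on, we write $p=p_m$. The purpose of this section is to show that very weak solutions in $L^p_\loc$ belong to $L^{m+1}_\loc$, so that Lemma~\ref{lem:bounded} applies to them.

The function $P$ from \eqref{eq:pm} satisfies $P<m+1$, and $P(s)\le\frac{ms+1}{1+s}\le m$ for $s\le1$. Moreover, $P(s)-m=\frac1{1+s}-\frac m{1+s^m}$ is positive for large $s$ and tends to zero as $s\to\infty$. Hence, the maximum is attained at some $\kappa>1$, which we fix, and $m<p<m+1$. We write $p=\pi_1+\pi_2$ with $\pi_1=\frac{m\kappa^m}{1+\kappa^m}$ and $\pi_2=\frac1{1+\kappa}$. The condition $P'(\kappa)=0$ reads $\pi_1(m-\pi_1)=\pi_2(1-\pi_2)$, and therefore
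\begin{equation}\label{eq:critical}
\frac{\pi_2(p-1)}{\pi_1}=\pi_2-\frac{\pi_2(1-\pi_2)}{\pi_1}=p-m .
\end{equation}
We define a continuous function $H\colon\re\to\re$ by
\[
H(c)=\begin{cases}
\frac12(1+c),&c\le1,\\[1mm]
\dfrac{1+c}{1+c^{1/m}},&1\le c\le\kappa^m,\\[3mm]
\dfrac{1+\kappa^m}{1+\kappa}\Big(\dfrac c{\kappa^m}\Big)^{\frac{p-1}m},&c\ge\kappa^m .
\end{cases}
\]
For $1<b<\kappa$, we compute
\begin{align*}
H'(b^m)&=\frac1{1+b}-\frac{1+b^m}{mb^{m-1}(1+b)^2},\\
\frac d{db}\big[H'(b^m)\big]&=-\frac{(m+1)(1-b^{1-m})+(m-1)(b-b^{-m})}{m(1+b)^3}<0 .
\end{align*}
At $c=1$, the derivative $H'$ jumps from $\frac12$ down to $\frac12-\frac1{2m}$. At $c=\kappa^m$, both one-sided derivatives equal $p-m$ by \eqref{eq:critical}, and
\begin{equation}\label{eq:Hprime}
H'(\kappa^m\xi^m)=(p-m)\xi^{p-m-1}\quad\text{for }\xi\ge1 .
\end{equation}
Thus, $H$ is increasing and concave, and $\mu=-H''$ is a non-negative measure on $[1,\infty)$ of total mass $\frac12$, with $\mu((c,\infty))=H'(c)$ for $c\ne1$.

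With $a(c)=\max\{1,c_+^{1/m}/\kappa\}$, we now set
\[
\Phi(\xi,\eta)=\begin{cases}
H(-\eta)\big(\xi+\max\{1,-\eta\}^{1/m}\big),&\xi\le a(-\eta),\\[1mm]
\xi^{p-m}(\xi^m-\eta),&\xi\ge a(-\eta).
\end{cases}
\]
The two expressions agree on the interface, which consists of the half-line $\{\xi=1,\ \eta\ge-\kappa^m\}$ and the curve $\{\eta=-\kappa^m\xi^m,\ \xi\ge1\}$. Hence, $\Phi$ is locally Lipschitz continuous. Its role is similar to that of Burkholder's function \cite{Bu} in martingale inequalities. We first decompose it into elementary pieces.

\begin{lemma}\label{lem:rep}
For $c\ge1$, let
\[
J_c(\xi,\eta)=(a(c)-\xi)_+(\eta+c)_+-a(c)c-a(c)\eta+c\,\xi .
\]
Then, for all $(\xi,\eta)\in\re^2$,
\[
\Phi(\xi,\eta)=\tfrac12(1+\xi-\eta)+\int_{[1,\infty)}J_c(\xi,\eta)\,d\mu(c).
\]
\end{lemma}

\begin{proof}
We have $J_c=-\xi\eta$ on the quadrant $\{\xi\le a(c),\ \eta\ge-c\}$, and $J_c$ is affine outside of it. Every bounded set lies in this quadrant for large $c$. Therefore, the right-hand side defines a locally Lipschitz function $\widetilde\Phi$. For fixed $\xi\ne1$,
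\[
\partial_\xi\widetilde\Phi(\xi,\eta)=\tfrac12+\int\big[c-\chi_{\{a(c)>\xi\}}(\eta+c)_+\big]\,d\mu(c).
\]
This is a locally Lipschitz function of $\eta$, and, by \eqref{eq:Hprime}, its derivative is a.\,e.\ equal to
\[
-\mu\big(\{c: c>-\eta,\ a(c)>\xi\}\big)=\begin{cases}-H'(-\eta),&\xi<a(-\eta),\\-(p-m)\xi^{p-m-1},&\xi>a(-\eta).\end{cases}
\]
The piecewise smooth function $\partial_\xi\Phi(\xi,\cdot)$ has the same derivative. It is also continuous. Indeed, for $\xi>1$, its one-sided limits at $\eta=-\kappa^m\xi^m$ are $H(\kappa^m)\xi^{p-1}$ and $(p+(p-m)\kappa^m)\xi^{p-1}$, and they agree because $p=P(\kappa)$. Consequently, $\partial_\xi(\Phi-\widetilde\Phi)$ does not depend on $\eta$, which means that $\Phi-\widetilde\Phi=R_1(\xi)+R_2(\eta)$.

For fixed $\eta$, both $\Phi$ and $\widetilde\Phi$ are affine in $\xi\le a(-\eta)$. Letting $\eta\to-\infty$, we see that $R_1$ is affine. For fixed $\xi>1$, both are affine in $\eta\ge-\kappa^m\xi^m$, so that $R_2$ is affine as well. On $\{\xi\le1,\ \eta\ge-1\}$, both functions equal $\frac12(1+\xi)(1-\eta)$. Hence, $\Phi=\widetilde\Phi$.
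\end{proof}

On the quadrant $\{\xi<-1,\ \eta>1\}$, the function $\Phi$ grows like $|\xi\eta|$, which is too fast for our purposes. We therefore define $G=0$ on this quadrant and $G=\Phi_+$ elsewhere. In particular,
\begin{equation}\label{eq:Gsquare}
G(\xi,\eta)=\tfrac12(1+\xi)_+(1-\eta)_+\quad\text{for }\xi\le1,\ \eta\ge-1 .
\end{equation}
From \eqref{eq:Gsquare} and the formula for $\Phi$, we read off that $G$ is continuous, non-decreasing in $\xi$ and non-increasing in $\eta$, that $G(\xi,\phi(\xi))=0$ for $|\xi|\ge1$, and that
\[
0\le G\le C(1+N)^p,\quad\text{where }N(\xi,\eta):=|\xi|+|\eta|^{1/m}.
\]
The following inequality is the core of this section. The first half of its proof is a contact set argument in the spirit of the parabolic Aleksandrov maximum principle \cite{Tso}; compare also the quasiconvex functions in \cite{Sv}.

\begin{lemma}\label{lem:qc}
Every function $W\colon X_h\to\re$ satisfies
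\[
\sum\big(G(\Delta_hW,D^-W)-\tfrac12\big)\ge0 .
\]
\end{lemma}

\begin{proof}
We first prove the inequality with $\Phi$ in place of $G$. Let $c\ge1$ and $a=a(c)$. Among the functions $V\ge W$ with
\[
\Delta_hV\le a\quad\text{and}\quad D^-V\ge-c\quad\text{on }X_h,
\]
which include the constant $\max W$, we choose one with minimal sum. At a point where $V>W$, one of the two constraints is an equality. Otherwise, we could slightly decrease $V$ there, and by \eqref{eq:touch} the constraints would persist at all other points. At a point where $V=W$, we have $\Delta_hW\le\Delta_hV$ and $D^-W\ge D^-V$. In both cases,
\[
(a-\Delta_hV)(D^-V+c)\le(a-\Delta_hW)_+(D^-W+c)_+ .
\]
By \eqref{eq:parts} and \eqref{eq:null}, the sum of the left-hand side is at least $\sum ac$. Hence, $\sum J_c(\Delta_hW,D^-W)\ge0$, and Lemma~\ref{lem:rep} gives
\begin{equation}\label{eq:qcPhi}
\sum\big(\Phi(\Delta_hW,D^-W)-\tfrac12\big)\ge0\quad\text{for every }W\colon X_h\to\re .
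\end{equation}

To pass from $\Phi$ to $G$, we solve a second obstacle problem. Let $\gamma(\xi)=\max\{1,\phi(\xi)\}$. Then, $\Phi(\xi,\gamma(\xi))=0$ for all $\xi$, and $\Phi\le G$ on $\{\eta\le\gamma(\xi)\}$. Among the functions $\widehat W\le W$ with
\[
D^-\widehat W\le\gamma(\Delta_h\widehat W)\quad\text{on }X_h,
\]
which include the constant $\min W$, we choose one with maximal sum. Since $\gamma$ is continuous and non-decreasing, we see as before that the constraint is an equality wherever $\widehat W<W$. At these points, $\Phi(\Delta_h\widehat W,D^-\widehat W)=0$. At the remaining points, \eqref{eq:touch} and the monotonicity of $G$ give
\[
\Phi(\Delta_h\widehat W,D^-\widehat W)\le G(\Delta_h\widehat W,D^-\widehat W)\le G(\Delta_hW,D^-W).
\]
As $G\ge0$, the first expression is bounded by the last one on all of $X_h$. It remains to apply \eqref{eq:qcPhi} to $\widehat W$.
\end{proof}

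We now symmetrize in order to cancel the linear terms in \eqref{eq:Gsquare}. We put
\[
E(\xi,\eta)=1-G(\xi,\eta)-G(-\xi,-\eta),\qquad\omega_q(y)=\min\{y^{m+1},y^q\}
\]
for $y\ge0$ and $0\le q\le m+1$. By \eqref{eq:Gsquare}, we have $E=\xi\eta$ on $[-1,1]^2$. Together with the other properties of $G$, this shows that
\begin{equation}\label{eq:E}
E(\xi,\phi(\xi))=\omega_0(|\xi|)\quad\text{and}\quad|E|\le C\,\omega_p(N)\le CN^p .
\end{equation}

\begin{lemma}\label{lem:Eineq}
Let $W\in L^1(\re^{n+1})$ have compact support, and assume that $\Delta W\in L^p(\re^{n+1})$ and $\partial_tW\in L^{p/m}(\re^{n+1})$. Then,
\[
\iint E\Big(\frac{\Delta W}\lambda,\frac{\partial_tW}{\lambda^m}\Big)\dxt\le0\quad\text{for every }\lambda>0 .
\]
\end{lemma}

\begin{proof}
Replacing $W$ by $\lambda^{-1}W(x,\lambda^{1-m}t)$, we may assume that $\lambda=1$. If $W$ is smooth, we add the inequalities of Lemma~\ref{lem:qc} for $W$ and $-W$, multiply by $h^{n+1}$ and let $h\to0$. The general case follows by mollification, since $E$ is continuous and $|E(\xi,\eta)|\le C(|\xi|^p+|\eta|^{p/m})$.
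\end{proof}

With this inequality at hand, we can improve the integrability of solutions.

\begin{lemma}\label{lem:higher}
Every very weak solution $u\in L^p_\loc(\Omega_T)$ belongs to $L^{m+1}_\loc(\Omega_T)$.
\end{lemma}

\begin{proof}
Suppose that $u\in L^q_\loc(\Omega_T)$ for some $q\in[p,m+1)$. We put $\bar q=\frac{n+2}{n+1}q$ and $s=\min\{\bar q,m+1\}$, and fix $Q_{2\varrho}\Subset\Omega_T$. The constants below may depend on $n,m,q,u$ and this cube, but not on $\lambda$, $r$, $R$.

We first construct a potential. For a suitable time $t_*$, the equation gives
\[
u(\cdot,t)-u(\cdot,t_*)=\Delta\int_{t_*}^t\phi(u)\,d\tau\quad\text{in $K_{2\varrho}$, for a.\,e.\ }t,
\]
where $u(\cdot,t_*)\in L^1(K_{2\varrho})$. A Newtonian potential provides $w_*\in L^1(K_{2\varrho})$ with $\Delta w_*=u(\cdot,t_*)$. Then, $w=w_*+\int_{t_*}^t\phi(u)\,d\tau$ satisfies
\[
\Delta w=u\quad\text{and}\quad\partial_tw=\phi(u)\quad\text{in }Q_{2\varrho},
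\]
and $\|w(\cdot,t)\|_{L^1(K_{2\varrho})}$ is bounded in $t$. The Gagliardo--Nirenberg inequality and the interior Calder\'on--Zygmund estimate yield, for a.\,e.\ $t$,
\[
\|w\|_{W^{1,\bar q}(K_\varrho)}^{\bar q}\le C\|w\|_{W^{2,q}(K_\varrho)}^q\|w\|_{L^1(K_\varrho)}^{\bar q-q}\le C\big(1+\|u\|^q_{L^q(K_{2\varrho})}\big).
\]
Hence, $F:=1+|w|+|\nabla w|\in L^s(Q_\varrho)$.

For $\frac\varrho2\le r<R\le\varrho$, we apply Lemma~\ref{lem:Eineq} to $W=\zeta w$, where $\zeta\in C_0^\infty(Q_R)$ is a standard cut-off function with $\zeta=1$ on $Q_r$. On $Q_r$, we have $(\Delta W,\partial_tW)=(u,\phi(u))$, while $N(\Delta W,\partial_tW)\le2|u|+C(R-r)^{-2}F$ on $Q_R$. By \eqref{eq:E}, we obtain, for every $\lambda>0$,
\begin{equation}\label{eq:main}
\begin{aligned}
\iint_{Q_r}\omega_0\Big(\frac{|u|}\lambda\Big)\dxt
&\le C\iint_{Q_R\setminus Q_r}\omega_p\Big(\frac{|u|}\lambda\Big)\dxt\\
&\quad+C\iint_{Q_R}\omega_p\Big(\frac F{\lambda(R-r)^2}\Big)\dxt .
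\end{aligned}
\end{equation}

Consider first the critical case $q=p$. Given $j\in\n$, we divide $[\frac\varrho2,\varrho]$ into $j$ intervals of equal length. For one of them, say $[r,R]$, the integral of $|u|^p$ over $Q_R\setminus Q_r$ is at most $C/j$. Since $\omega_p(y)\le\min\{y^p,y^s\}$, inequality \eqref{eq:main} implies
\[
|Q_{\varrho/2}\cap\{|u|>\lambda\}|\le C\big(\lambda^{-p}j^{-1}+\lambda^{-s}j^{2s}\big).
\]
For $\lambda\ge1$, we choose $j=\lceil\lambda^\sigma\rceil$ with $\sigma=\frac{s-p}{2s+1}>0$, which bounds the right-hand side by $C\lambda^{-p-\sigma}$. Thus, $u\in L^{p+\sigma/2}_\loc(\Omega_T)$.

We may therefore assume that $q>p$. For $e\in\{0,p\}$, a direct computation using $e<q<m+1$ shows that
\[
C^{-1}\omega_q(y)\le\int_1^\infty\omega_e(y/\theta)\,\theta^{q-1}\,d\theta\le C\omega_q(y)\quad\text{for all }y\ge0 .
\]
We replace $\lambda$ by $\lambda\theta$ in \eqref{eq:main} and integrate against $\theta^{q-1}d\theta$ over $(1,\infty)$. As $\omega_q(y)\le\min\{y^q,y^s\}$, the function $I(r)=\iint_{Q_r}\omega_q(|u|/\lambda)\dxt$ is bounded and satisfies
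\[
I(r)\le C_1\big(I(R)-I(r)\big)+C\lambda^{-s}(R-r)^{-2s}.
\]
We fill the hole by adding $C_1I(r)$ to both sides, and apply Lemma~\ref{lem:tools}\,(c). This gives
\[
\iint_{Q_{\varrho/2}}\omega_q\Big(\frac{|u|}\lambda\Big)\dxt\le C\lambda^{-s}\quad\text{for every }\lambda>0 .
\]
If $s=m+1$, we multiply by $\lambda^{m+1}$ and let $\lambda\to\infty$ to conclude that $u\in L^{m+1}(Q_{\varrho/2})$. Otherwise, we obtain $u\in L^{q'}_\loc(\Omega_T)$ for every $q'<\frac{n+2}{n+1}q$ and repeat the argument. After finitely many steps, we arrive at $s=m+1$.
\end{proof}

\section{Approximate solutions below the critical exponent}\label{sec:irr}

In this section, $Q=(0,1)^{n+1}$ and $\D W=(\Delta W,\partial_tW)$. If $\D W$ takes values in the graph of $\phi$, then $u=\Delta W$ solves the porous medium equation. For $q>m$, we measure the deviation from this graph by
\[
d_q(\xi,\eta)=|\eta-\phi(\xi)|\,N(\xi,\eta)^{q-m}.
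\]
Since $|\eta-\phi(\xi)|\le N(\xi,\eta)^m$, we have
\begin{equation}\label{eq:dq}
|\eta-\phi(\xi)|^{q/m}\le d_q(\xi,\eta)\le N(\xi,\eta)^q .
\end{equation}
By the \emph{copy} of $\psi\in C_0^\infty(Q)$ on a parabolic cube $(x_0,t_0)+(0,r)^n\times(0,r^2)$, we mean the function $r^2\psi(\frac{x-x_0}r,\frac{t-t_0}{r^2})$. Passing to a copy does not change the mean value of any function of $\D\psi$.

We start with the parabolic version of a familiar fact about quasiconvex envelopes.

\begin{lemma}\label{lem:env}
Let $F\colon\re^2\to[0,\infty)$ be continuous, and define
\[
\overline F(A)=\inf_{\psi\in C_0^\infty(Q)}\iint_QF(A+\D\psi)\dxt\quad\text{for }A\in\re^2 .
\]
Then, $\overline F\le F$, and $\overline F$ is convex in each of its two variables separately.
\end{lemma}

\begin{proof}
The choice $\psi=0$ gives $\overline F\le F$. Let $A=\theta_1A_1+\theta_2A_2$ with $\theta_i>0$ and $\theta_1+\theta_2=1$, where $A_i=A+b_ie$ and $e$ is one of the two coordinate vectors. Let $\eps>0$ be small. By mollifying a step function of mean zero and integrating twice, we find a smooth $1$-periodic function $\chi$ such that $\chi''$ lies between $b_1$ and $b_2$, and $\chi''=b_i$ on an interval of length $\theta_i-\eps$. Let $\zeta\in C_0^\infty(Q)$, $0\le\zeta\le1$, be equal to $1$ on an open cube of measure $1-\eps$. For $j\in\n$, we put
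\[
\psi=j^{-2}\zeta\,\chi(jx_1)\quad\text{if }e=(1,0),\qquad\psi=j^{-1}\zeta\,\chi'(jt)\quad\text{if }e=(0,1).
\]
For large $j$, we have $|\D\psi|\le|b_1-b_2|+1$, and $A+\D\psi=A_i$ on disjoint open sets $O_i$ with $|O_i|\ge\theta_i-2\eps$. We fill $O_i$, up to a set of measure $\eps$, with finitely many disjoint parabolic cubes. On each of them, we add to $\psi$ the copy of a function which attains the infimum $\overline F(A_i)$ up to $\eps$. This shows that $\overline F(A)\le\theta_1\overline F(A_1)+\theta_2\overline F(A_2)+C\eps$ with $C$ independent of $\eps$.
\end{proof}

The next lemma removes the deviation from the graph at a controlled cost. Its proof uses the staircase of \cite{CT}, with steps of geometrically growing size.

\begin{lemma}\label{lem:step}
Let $m<q\le q'<p$. There exists $C_*=C_*(m,q,q')\ge1$ with the following property. For every $W\in C_0^\infty(Q)$ and every $\eps>0$, there is $\psi\in C_0^\infty(Q)$ such that $|\psi|\le\eps$ and
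\begin{gather*}
\iint_QN(\D\psi)^q\dxt\le C_*\iint_Qd_q(\D W)\dxt+\eps,\\
\iint_Qd_{q'}(\D W+\D\psi)\dxt\le\eps .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$, $A_0=(\xi_0,\eta_0)\in\re^2$ and $F(A)=N(A-A_0)^q+\Lambda d_{q'}(A)$. We claim that
\begin{equation}\label{eq:claim}
\overline F(A_0)\le C_*d_q(A_0)
\end{equation}
with $C_*$ independent of $\Lambda$ and $A_0$. This is trivial if $A_0$ lies on the graph of $\phi$. Since $N$ and $d_{q'}$ are even, we may thus assume that $\delta=\phi(\xi_0)-\eta_0>0$. For $\rho\in(1,2]$, we put
\[
N_0=N(A_0),\qquad a_j=2N_0\rho^j,\qquad S_j=(a_j,-\kappa^ma_j^m),\qquad S_j'=(a_{j+1},-\kappa^ma_j^m).
\]
The point $S_j$ is a convex combination of $S'_j$ and $(-\kappa a_j,-\kappa^ma_j^m)$, in which $S_j'$ has the weight $\frac{1+\kappa}{\rho+\kappa}$. In turn, $S_j'$ is a convex combination of $S_{j+1}$ and $(a_{j+1},a_{j+1}^m)$, in which $S_{j+1}$ has the weight $\frac{\rho^m+\kappa^m}{\rho^m(1+\kappa^m)}$. The two auxiliary points lie on the graph, so that $F\le Ca_j^q$ there. Lemma~\ref{lem:env} therefore gives
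\[
\overline F(S_j)\le Ca_j^q+\vartheta(\rho)\overline F(S_{j+1}),\qquad\vartheta(\rho)=\frac{1+\kappa}{\rho+\kappa}\cdot\frac{\rho^m+\kappa^m}{\rho^m(1+\kappa^m)} .
\]
Since $\vartheta(1)=1$ and $\vartheta'(1)=-P(\kappa)=-p<-q'$, we can fix $\rho$ so that $\vartheta(\rho)\rho^{q'}<1$. Then, $\vartheta(\rho)^jF(S_j)\to0$ by \eqref{eq:dq}, and iteration yields $\overline F(S_0)\le CN_0^q$.

The point $S=(\xi_0,-\kappa^ma_0^m)$ lies on the horizontal segment between $S_0$ and the graph, whence $\overline F(S)\le CN_0^q$. Finally, $A_0$ is a convex combination of $S$ and $(\xi_0,\phi(\xi_0))$, in which $S$ has the weight $\delta/(\phi(\xi_0)+\kappa^ma_0^m)\le\delta N_0^{-m}$. Thus, $\overline F(A_0)\le\delta^{q/m}+C\delta N_0^{q-m}$, and \eqref{eq:claim} follows from \eqref{eq:dq}.

By \eqref{eq:claim} and continuity, for each $A_0$ there are $\psi_0\in C_0^\infty(Q)$ and an open neighborhood $\mathcal U$ of $A_0$ such that
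\[
\iint_Q\big[N(\D\psi_0)^q+\Lambda d_{q'}(B+\D\psi_0)\big]\dxt\le C_*\iint_Qd_q(B)\dxt+\eps
\]
for every continuous map $B\colon Q\to\mathcal U$. Finitely many of these neighborhoods cover the range of $\D W$. We divide $Q$ into congruent parabolic cubes with $r=1/j$. For large $j$, the map $\D W$ sends each of them into one of the neighborhoods, and on that cube we let $\psi$ be the copy of the corresponding $\psi_0$. Then, $|\psi|\le\eps$ for large $j$, and
\[
\iint_Q\big[N(\D\psi)^q+\Lambda d_{q'}(\D W+\D\psi)\big]\dxt\le C_*\iint_Qd_q(\D W)\dxt+\eps .
\]
As the right-hand side does not depend on $\Lambda$, it remains to choose $\Lambda$ large enough.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We now combine the preceding lemmas, starting with the result on supersolutions.

\begin{proof}[Proof of Theorem \ref{thm:super}]
By Lemma~\ref{lem:super}, (i) implies (ii), \eqref{eq:range1} and \eqref{eq:range2}. Letting $k\to\infty$ shows that (ii) implies (i), and (iii) implies (ii) by Lemma~\ref{lem:known}\,(a).

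Assume (i) and (ii), and consider the lower semicontinuous function
\[
u_*(z)=\lim_{r\to0}\essinf_{Q_r(z)}u .
\]
We have $u_*\le u$ at all Lebesgue points of $u$, and $\min\{u,k\}\le u_*$ a.\,e.\ for every $k$ by Lemma~\ref{lem:known}\,(b). Hence, $u_*=u$ a.\,e., and $u_*$ is finite on a dense set. To verify the comparison principle, let $w\in C^0(\overline{U_{t_1,t_2}})$ be a weak solution with $w\le u_*$ on $\partial_pU_{t_1,t_2}$. The functions
\[
f=(w-u_*)_+,\qquad g=(\phi(w)-u_*^m)_+
\]
are bounded and upper semicontinuous, and they vanish on $\partial_pU_{t_1,t_2}$. By Lemma~\ref{lem:kato}\,(a), they satisfy $\partial_tf\le\Delta g$. Let $t_3\in(t_1,t_2)$ and $\eps>0$. There are a non-empty compact set $K\subset U$ and $t_1'\in(t_1,t_3)$ such that $f+g<\eps$ in $U_{t_1,t_3}\setminus(K\times(t_1',t_3))$.

We take a smooth open set $V$ with $K\subset V\Subset U$ and solve $-\Delta e=1$ in $V$ with $e=0$ on $\partial V$. Then, $0<e\le C(\Omega)$ in $V$. Let $\theta$ be a smooth convex function which vanishes near $0$, with $0\le\theta'\le1$ and $\theta'=1$ on $[\frac12\min_Ke,\infty)$. Let $\chi\in C_0^\infty(t_1,t_3)$ increase from $0$ to $1$ on $(t_1,t_1')$ and be non-increasing afterwards. We use the test function $\ph=\chi(t)\theta(e(x))$. Since $\Delta\ph$ has integral zero, and since $g<\eps$ wherever $\chi\,\theta''(e)\ne0$, we get
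\begin{align*}
0&\le\iint_{V_{t_1,t_3}}\Big[f\chi'\theta(e)+\chi\,(g-\eps)\big(\theta''(e)|\nabla e|^2-\theta'(e)\big)\Big]\dxt\\
&\le C\eps-\iint_{K\times(t_1',t_3)}\chi g\dxt
\end{align*}
with $C=C(\Omega,T)$. Letting $\chi\to1$ on $(t_1',t_3)$, we conclude that $\iint_{U_{t_1,t_3}}g\dxt\le C\eps$. As $\eps$ and $t_3$ were arbitrary, $w\le u$ a.\,e.\ in $U_{t_1,t_2}$. By the continuity of $w$, this gives $w\le u_*$ everywhere in $U_{t_1,t_2}$, and (iii) follows.

For the optimality, we place the origin inside the space-time cylinder and consider the Barenblatt solution
\[
\mathcal B(x,t)=t^{-\lambda}\Big(1-\frac{\lambda(m-1)}{2mn}\frac{|x|^2}{t^{2\lambda/n}}\Big)_+^{\frac1{m-1}},\qquad\frac1\lambda=m-1+\frac2n,
\]
extended by zero for $t\le0$. It belongs to $L^m_\loc$, and $\partial_t\mathcal B-\Delta\mathcal B^m$ is a positive multiple of the Dirac measure. Near the free boundary, $|\nabla\mathcal B^\alpha|$ is comparable to the distance from it raised to the power $\frac\alpha{m-1}-1$. Hence, \eqref{eq:range1} and \eqref{eq:range2} fail for $0<\alpha\le\frac{m-1}2$. For $\alpha>\frac{m-1}2$, scaling gives
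\[
\int_{\re^n}|\nabla\mathcal B^\alpha|^2\,dx=c\,t^{-\lambda(2\alpha-1+\frac2n)}\quad\text{with }c>0,
\]
which is not integrable at $t=0$ if $\alpha\ge\frac m2$. Since the support of $\mathcal B(\cdot,t)$ shrinks to the origin as $t\to0$, \eqref{eq:range2} fails in this range as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signed}]
Clearly, (iv) implies (ii) and (iii). Moreover, (iii) implies (i), because $2m>m+1>p_m$. If (i) holds, then $u\in L^{m+1}_\loc(\Omega_T)$ by Lemma~\ref{lem:higher}. Therefore, Lemma~\ref{lem:bounded} applies under either of the assumptions (i) and (ii). It provides the Sobolev regularity in (iv) and shows that $u$ is a locally bounded weak solution in $C^0((0,T);L^{m+1}_\loc(\Omega))$. The H\"older continuity follows from Lemma~\ref{lem:known}\,(c).
\end{proof}

It remains to construct the counterexample.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
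We fix exponents $m<q_1<q_2<\dots$ converging to $p$, and denote by $C_j$ the constant of Lemma~\ref{lem:step} for $(q,q')=(q_j,q_{j+1})$. We also fix open cubes $O_j\subset Q$ such that every non-empty open subset of $Q$ contains $O_j$ for infinitely many $j$. Starting from $W_0=0$, we construct $W_j\in C_0^\infty(Q)$ and non-negative $\ph_j\in C_0^\infty(O_j)$ with integral $1$ such that, for $j\ge1$,
\begin{gather}
\iint_Qd_{q_{j+1}}(\D W_j)\dxt<\frac{2^{-(j+1)p}}{C_{j+1}},\label{eq:it1}\\
\iint_QN(\D W_j-\D W_{j-1})^{q_j}\dxt<2^{-jp},\label{eq:it2}\\
\iint_QW_j\,\Delta\ph_i\dxt>i\quad\text{for }1\le i\le j.\label{eq:it3}
\end{gather}
Note that \eqref{eq:it1} also holds for $j=0$.

Given $W_{j-1}$, Lemma~\ref{lem:step} with sufficiently small $\eps$ provides a function $W'=W_{j-1}+\psi$ which, in place of $W_j$, satisfies \eqref{eq:it1}, \eqref{eq:it2}, and \eqref{eq:it3} for $i<j$. Next, we choose $\psi'\in C_0^\infty(Q)$ with $\max\Delta\psi'>j+\max|\Delta W'|$. We let $W_j$ be the sum of $W'$ and the copy of $\psi'$ on a small parabolic cube in $O_j$. As this cube shrinks, the copy tends to zero uniformly, while its image under $\D$ stays bounded. Hence, the strict inequalities satisfied by $W'$ persist if the cube is small enough. Moreover, $\Delta W_j>j$ on a non-empty open subset of $O_j$. Choosing $\ph_j$ with support in this set gives \eqref{eq:it3} for $i=j$.

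By \eqref{eq:it2} and H\"older's inequality, $\|N(\D W_j-\D W_{j-1})\|_{L^q(Q)}\le2^{-j}$ whenever $m\le q\le q_j$. Consequently, there are functions $u$ and $v$, vanishing outside $Q$, such that
\[
\Delta W_j\to u\ \text{ in }L^q(\re^{n+1}),\qquad\partial_tW_j\to v\ \text{ in }L^{q/m}(\re^{n+1})
\]
for every $q\in[m,p)$. From \eqref{eq:it1} and \eqref{eq:dq}, we obtain $v=\phi(u)$. Passing to the limit in $\partial_t\Delta W_j=\Delta\partial_tW_j$, we see that $u$ is a very weak solution in $\re^{n+1}$. Finally, \eqref{eq:it3} gives $\iint_Qu\,\ph_i\dxt\ge i$ for all $i$, so that $u$ is essentially unbounded on every non-empty open subset of $Q$. By Theorem~\ref{thm:signed}, it cannot belong to $L^{p_m}$ on any such set.
\end{proof}

\end{document}
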